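\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tE}{\widetilde{\mathcal{E}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tH}{\widetilde{H}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Optimal regularity of fractional stable solutions]{The optimal regularity exponent for stable solutions of fractional semilinear equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the exponent $\delta_*(n,s)$ which governs stable solutions of $(-\Delta)^su=f(u)$ for an arbitrary non-negative convex $f$. It is a H\"older exponent in low dimensions and a rate of blow-up in high dimensions, and it cannot be improved when $n\geq6$ and $\delta_*<2s$. We deduce the critical dimension for touchdown in the fractional MEMS problem. For $f(u)=\lambda(1-u)^{-2}$ and every $s\in(0,1)$, the last regular dimension is $7$. The proof carries out the transformation behind the Ciesielski-Taylor identity in all angular modes simultaneously.

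\bigskip

\noindent\textsc{R\'esum\'e.} Nous d\'eterminons l'exposant optimal de r\'egularit\'e des solutions stables de $(-\Delta)^su=f(u)$, pour $f$ convexe et positive, et nous en d\'eduisons la dimension critique du probl\`eme MEMS fractionnaire. La preuve applique \`a tous les modes angulaires la transformation qui sous-tend l'identit\'e de Ciesielski-Taylor.
\end{abstract}

\maketitle

\section{Introduction}

Fix $s\in(0,1)$, write $L=(-\Delta)^s$, and let $\cE(g,h)=\int L^{1/2}g\,L^{1/2}h$ and $\cE(g)=\cE(g,g)$. Let $f$ be a smooth convex function on an interval. A \emph{stable solution} in an open set $\Omega\subset\R^n$ is a function $u$, smooth in $\Omega$, such that $\|u\|_{L^1_s}=\int|u(x)|(1+|x|)^{-n-2s}dx$ is finite and
\begin{equation}\label{eq}
Lu=f(u)\ \text{ in }\Omega,\qquad \int f'(u)\varphi^2\leq\cE(\varphi)\ \text{ for all }\varphi\in C_c^\infty(\Omega).
\end{equation}
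We are interested in estimates for $u$ which do not depend on $f$.

For $s=1$, Cabr\'e and Capella \cite{CC} showed that radial stable solutions are bounded when $n\leq9$, and Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} removed the symmetry assumption. For $s<1$, Ros-Oton and Serra \cite{RS} observed that the singular solution $-2s\log|x|$ is unstable precisely when
\begin{equation}\label{threshold}
\frac{\Gamma(\frac n2)\Gamma(1+s)}{\Gamma(\frac n2-s)}>\frac{\Gamma^2(\frac{n+2s}4)}{\Gamma^2(\frac{n-2s}4)}.
\end{equation}
Ros-Oton \cite{RO} proved boundedness under \eqref{threshold} for $f(u)=\lambda e^u$ in symmetric domains. Sanz-Perela \cite{SP} treated radially decreasing solutions and general $f$: they are bounded if $s+1-\frac n2+\sqrt{n-1}$ is positive, and otherwise they are $O(|x|^\delta)$ for each $\delta$ below this number. Cabr\'e and Sanz-Perela \cite{CS} obtained a H\"older estimate for $s=\frac12$ and $n\leq4$. Recently Xiao \cite{X} established a universal H\"older estimate for non-negative convex $f$ in the whole range \eqref{threshold}. Bounds on the dimension of the singular set followed in \cite{sing}.

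The threshold for boundedness is therefore known. Two further questions are, to our knowledge, open for $s<1$, even for radial solutions. The first asks for the best exponent: how smooth is $u$ when \eqref{threshold} holds, and how singular can it be otherwise? The second concerns nonlinearities which blow up at $u=1$, as in models of micro-electro-mechanical systems (MEMS): in which dimensions can stable solutions \emph{touch down}, that is, approach the value $1$? For $s=1$ the last regular dimension is $7$ when $f(u)=\lambda(1-u)^{-2}$, see Ghoussoub and Guo \cite{GG}. For non-integrable $f$ it is $6$, by Bruera and Cabr\'e \cite{BC} under an additional condition on $f$, and by Peng and Villegas \cite{PV} for radial solutions.

We answer both questions in terms of the unique root $\delta_*=\delta_*(n,s)$ in $(s+1-\frac n2,2)$ of
\begin{equation}\label{deltastar}
\frac{\Gamma(\frac{n+\delta}2)\,\Gamma(1+s-\frac\delta2)}{\Gamma(\frac{n+\delta}2-s)\,\Gamma(1-\frac\delta2)}=\frac{\Gamma^2(\frac{n+2s}4)}{\Gamma^2(\frac{n-2s}4)},\qquad n\geq6.
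\end{equation}
Condition \eqref{threshold} says that $\delta_*>0$. We prove that $f(u)$ obeys, in every ball, the same bound as $|x|^{\delta-2s}$, for each $\delta<\min(\delta_*,2s)$. When $\delta_*<2s$ this is false for $\delta>\delta_*$. We do not treat the endpoint $\delta=\delta_*$ or H\"older exponents above $2s$. The case of some unspecified $\delta>0$ is the theorem of \cite{X}, which we do not use.

The method comes from the Ciesielski-Taylor identity \cite{CT}, which relates Bessel processes whose dimensions differ by two. Kyprianou and Patie \cite{KP} traced this identity to the map
\[
\cT_\beta\psi(z)=\frac{z}{z+\beta}\,\psi(z+\beta),
\]
and to the fact that it sends Laplace exponents of spectrally negative L\'evy processes to Laplace exponents. Define $\psi$ by $L|x|^z=-\psi(z)|x|^{z-2s}$. This is the exponent associated with the radial part of the isotropic $2s$-stable process \cite{CPP}, and \eqref{deltastar} reads
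\[
\cT_{2s}\psi(\delta-2s)=\psi(s-\tfrac n2).
\]
We apply $\cT_{2s}$ to every angular mode of $L$ and find that the result is again a Markov generator. The operator which intertwines the two generators takes over the role played by the radial derivative in \cite{CC,SP}. The main work is an inequality between the two symbols which is exact at $\delta_*$.

Section 2 studies the transformation. Section 3 states and proves the regularity theorem, and Section 4 deals with touchdown. The examples of Section 5 show that the results are sharp and make the dimensions explicit.

\section{The transformation $\cT_{2s}$ in all angular modes}

In this section $n\geq5$, $r=|x|$, $\nu=\frac n2-1$ and $a=\frac n2-s$. Put
\[
\phi(z)=2^s\,\frac{\Gamma(\frac{z+1+s}2)}{\Gamma(\frac{z+1-s}2)},\qquad \Theta_\mu(z)=\phi(\mu+z)\phi(\mu-z).
\]
Let $(Y_j)$ be a real orthonormal basis of spherical harmonics, with $Y_j$ of degree $\ell_j$. The Mellin transform diagonalises $L$, see \cite{Y}: if $g=r^{-a}\sum_jh_j(\log r)Y_j$, then
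\begin{equation}\label{mellin}
\cE(g)=\sum_j\int_\R\Theta_{\nu+\ell_j}(i\xi)\,|\widehat h_j(\xi)|^2d\xi .
\end{equation}
The same formula holds with $s$ replaced by $s-1$ throughout. We also recall Hardy's inequality $\cE(g)\geq\Theta_\nu(0)\int g^2r^{-2s}$, which is strict for non-zero $g\in H^s$.

We have $\psi(z)=-\Theta_\nu(z+a)$. The recurrence
\begin{equation}\label{rec}
\phi(z+2)=\frac{z+1+s}{z+1-s}\,\phi(z)
\end{equation}
gives
\begin{equation}\label{T}
\Theta_{\nu+\ell+1}(z+a-1)=\frac{z-\ell-2s}{z-\ell}\,\Theta_{\nu+\ell}(z+a).
\end{equation}
For $\ell=0$ the right-hand side is $-\cT_{2s}\psi(z-2s)$. Up to a translation of the variable, then, $\cT_{2s}$ raises the degree $\ell$ by one.

To do this for all $\ell$ at once, fix a real linear isometry $J$ of $L^2(S^{n-1})$ which maps harmonics of degree $\ell$ into harmonics of degree $\ell+1$. One exists because the dimensions of these spaces increase. Let $\Lambda$ be multiplication by $\ell$ on harmonics of degree $\ell$. Both operators act on $\R^n$ in the angular variable, so they commute with multiplication by radial functions. Define
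\[
D=\frac1r\Lambda-\partial_r,\qquad \tH=J^*(-\Delta)J,\qquad \tE(g,h)=\cE(Jg,Jh).
\]
The range of $J$ reduces $-\Delta$. Hence $\tE$ is the form of $\tH^s$, and it is given by \eqref{mellin} with $\ell_j+1$ in place of $\ell_j$. The first lemma is our counterpart of \cite[Lemma 2.1]{KP}.

\begin{lemma}\label{lem:markov}
{\rm(i)} The semigroup $e^{-t\tH}$ preserves positivity.

{\rm(ii)} $JD=\mathcal U(-\Delta)^{1/2}$, where $\mathcal U$ is an isometry of $L^2(\R^n)$ commuting with $\Delta$. In particular, for $u\in C_c^\infty(\R^n)$ and $\varphi\in H^1$,
\[
\tE(Du,\varphi)=\int D(Lu)\,\varphi,\qquad \|\tH^{(s-1)/2}Du\|_2^2=\cE(u),\qquad \|JDu\|_{H^{-1}}\leq\|u\|_2 .
\]

{\rm(iii)} If $u$ is smooth in a ball centred at $0$ and $f$ is convex, then $D(f(u))\leq f'(u)Du$ in that ball.
\end{lemma}

\begin{proof}
The spherical Laplacian has eigenvalues $\ell(\ell+n-2)$, so the form of $\tH$ is
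\begin{equation}\label{q}
q(g)=\int|\nabla g|^2+\int r^{-2}g\,(2\Lambda+n-1)g .
\end{equation}
Its domain is $H^1$, by Hardy's inequality. Now $e^{-t\Lambda}g(\theta)$ is the value at $e^{-t}\theta$ of the harmonic extension of $g$, so $e^{-t\Lambda}$ is a Markov semigroup. Thus $q$ is a sum of Markovian forms, which proves (i). Jensen's inequality for $e^{-t\Lambda}$ gives $\Lambda f(u)\leq f'(u)\Lambda u$, as in \cite{CoCo}, and this proves (iii).

On functions $g(r)Y$ with $Y$ of degree $\ell$, the Hankel transform with kernel $r^{-\nu}\mathsf J_\mu(kr)$, $\mu=\nu+\ell$, turns $-\Delta$ into multiplication by $k^2$. Here $\mathsf J_\mu$ is the Bessel function. On the same functions $D$ acts by $g\mapsto-r^\ell(r^{-\ell}g)'$. Since $(z^{\mu+1}\mathsf J_{\mu+1})'=z^{\mu+1}\mathsf J_\mu$, an integration by parts shows that the transform of order $\mu+1$ of $-r^\ell(r^{-\ell}g)'$ is $k$ times the transform of order $\mu$ of $g$. This is (ii).
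\end{proof}

We next compare the symbols of $\tE$ and $\cE$. Let $Z$ be a random variable with density $\sin(\pi s)/(2s(\cosh\pi y+\cos\pi s))$. Its characteristic function is $\sinh(st)/(s\sinh t)$ and its variance is $\sigma^2=(1-s^2)/3$. The classical formulae for the digamma function give, for $\Re z>0$,
\begin{equation}\label{F}
F(z):=\frac{\phi'(z)}{\phi(z)}=\sum_{k\geq0}\int_{-s}^s\frac{dt}{(z+2k+1+t)^2}=\int_0^\infty e^{-zt}\frac{\sinh st}{\sinh t}\,dt=s\,\E\frac{z}{z^2+Z^2}.
\end{equation}
Since $\phi(z)\sim z^s$ at infinity,
\begin{equation}\label{logphi}
\log\phi(z)=s\,\E\log(z+iZ).
\end{equation}
For $x,\xi>0$ put $R=x^2+\xi^2$ and $\omega=\nu^2/(\nu^2+\xi^2)$, and define real numbers $b,m,b_0$ by
\[
F(x+i\xi)=\frac{xb-i\xi m}{R},\qquad b_0=xF(x).
\]

\begin{lemma}\label{lem:bm}
For all $x,\xi>0$,
\begin{gather}
\frac{sx^2}{x^2+\sigma^2}\leq b_0\leq\min(s,b),\qquad 0\leq m\leq b,\label{b1}\\
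s\Big(1-\frac{3\sigma^2}{x^2}\Big)\leq m\leq s\Big(1+\frac{\sigma^2}{16x^2}\Big),\label{b2}\\
\frac xR(b-m)-\frac\omega x(b_0-m)\leq s\sigma^2\,\frac{\xi^2}{\nu^2+\xi^2}\,\frac{3\nu^2+2x^2}{x^3R}.\label{b3}
\end{gather}
\end{lemma}

\begin{proof}
Put $y=Z^2/x^2$, $T=\xi^2/x^2$, $d=1+T-y$ and $Q=d^2+4y$. The last expression in \eqref{F} gives
\begin{gather*}
b_0=s\,\E\frac1{1+y},\qquad b-b_0=s\,\E\frac{Ty(5+y+T)}{(1+y)Q},\\
b-m=s\,\E\frac{2(1+T)y}{Q},\qquad m-s=s\,\E\frac{y(d-4)}{Q}.
\end{gather*}
The series in \eqref{F} shows that $m\geq0$. With Jensen's inequality this proves \eqref{b1}.

Since $y\geq\max(0,1-d)$, we have $4-d\leq3Q$ and $1+T=d+y\leq Q$. Also $16(d-4)\leq d^2\leq Q$. Hence $-3\leq(d-4)/Q\leq\frac1{16}$, which proves \eqref{b2}.

Finally, $1-\omega=\omega Tx^2/\nu^2$, and so the left-hand side of \eqref{b3} equals
\[
\frac{s\omega T}{x}\,\E\Big[\frac yQ\Big(\frac{2x^2}{\nu^2}+\frac{3+T-y}{1+y}\Big)\Big].
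\]
We have $3+T-y\leq3(1+T)$, and $(1+y)Q\geq(1+y)(d^2+y)\geq(1+T)^2$ by the Cauchy-Schwarz inequality. The expectation is therefore at most $(3+2x^2/\nu^2)\,\E y/(1+T)$, which gives \eqref{b3}.
\end{proof}

By the series in \eqref{F}, $\phi$ is increasing and strictly log-concave on $(s-1,\infty)$. So $\Theta_{\nu+1}(\gamma)$ decreases strictly from $\phi(\nu+1)^2$ to $0$ on $[0,\nu+2-s]$, and there is a unique $\gamma_*$ in this interval with
\[
\Theta_{\nu+1}(\gamma_*)=\Theta_\nu(0).
\]
This is equation \eqref{deltastar}, with $\delta_*=\gamma_*+s-\nu$. For a given $\gamma$ we write $x_\pm=\nu+1\pm\gamma$.

\begin{lemma}\label{lem:loc}
If $0\leq\gamma<\nu+1$ and $x_+^2(x_-^2+\sigma^2)<\nu^4$, then $\gamma_*<\gamma$. Moreover $2\nu+1<\gamma_*^2<2\nu+3$ for $n\geq6$, and $\gamma_*^2<2\nu+2$ for $n\geq8$.
\end{lemma}

\begin{proof}
By \eqref{b1} and \eqref{logphi},
\[
\phi(x_+)\leq\phi(\nu)(x_+/\nu)^s,\qquad \phi(x_-)\leq(x_-^2+\sigma^2)^{s/2},\qquad \phi(\nu)\geq\nu^s.
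\]
The first claim follows. If $\gamma^2=2\nu+1+j$, then $x_+x_-=\nu^2-j$, and the hypothesis holds as soon as $x_+^2<3j(2\nu^2-j)$. This is true for $(j,\nu)=(2,2)$ and $(1,3)$. It remains true for larger $\nu$, because $x_+/\nu$ decreases. If $\gamma^2=2\nu+1$, then \eqref{logphi} gives
\[
\log\frac{\Theta_{\nu+1}(\gamma)}{\Theta_\nu(0)}=s\,\E\log\Big|1-\frac{2i\gamma Z}{\nu^2+Z^2}\Big|>0.\qedhere
\]
\end{proof}

Set $\bar\gamma=\gamma_*$ if $n\geq6$ and $\bar\gamma=2$ if $n=5$. Note that $\bar\gamma<\frac n2$. The next inequality is the heart of the paper. For $n\geq6$ it is an equality at $\mu=\nu$, $\xi=0$.

\begin{lemma}\label{lem:symbol}
For all $\mu\in\{\nu,\nu+1,\dots\}$ and $\xi\in\R$,
\[
\Re\Theta_{\mu+1}(\bar\gamma+i\xi)\geq\Theta_\mu(i\xi).
\]
\end{lemma}

\begin{proof}
Write $\gamma=\bar\gamma$ and $\Phi(\vartheta)=-\log\cos\vartheta$. It is enough to show that the logarithm of $\Theta_{\mu+1}(\gamma+i\xi)/\Theta_\mu(i\xi)$ lies in the convex set
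\[
\mathcal C=\{P-i\vartheta:\ |\vartheta|<\pi/2,\ P\geq\Phi(\vartheta)\}.
\]
By \eqref{logphi} this logarithm is $s\,\E\log G(\xi+Z)$, where
\[
G(y)=\frac{(\mu+1+\gamma+iy)(\mu+1-\gamma-iy)}{\mu^2+y^2}.
\]
If $\gamma^2\leq2\mu+1$, then $\Re G\geq1$, so that $\log G\in\mathcal C$. As $0\in\mathcal C$, the claim follows by convexity. (This step is a scalar version of an inequality for fractional powers of accretive operators, compare \cite{K}.) By Lemma \ref{lem:loc}, only the case $n\geq6$, $\mu=\nu$ is left, and we may assume $\xi>0$.

In that case the logarithm is $P-i\vartheta$, where
\[
P=\int_{x_-}^{x_+}\operatorname{sgn}(x-\nu)\frac{xb}R\,dx,\qquad \vartheta=\int_{x_-}^{x_+}\frac{\xi m}R\,dx .
\]
The definition of $\gamma_*$ says that $\int_{x_-}^{x_+}\operatorname{sgn}(x-\nu)\,b_0\,dx/x=0$. We shall subtract $\omega$ times this identity from $P$, using
\[
\frac xR-\frac\omega x=\tau(x)\frac\xi R,\qquad \tau(x)=\frac{\xi(x-\nu^2/x)}{\nu^2+\xi^2}.
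\]

The measure $d\pi=\xi\,dx/R$ on $(0,\infty)$ gives mass $\arctan t$ to the set $\{|\tau|\leq t\}$. Indeed, this set is an interval $[x_1,x_2]$ with $x_1x_2=\nu^2$ and $x_2-x_1=t(\nu^2+\xi^2)/\xi$. Suppose that $k$ has bounded support, $0\leq k\leq\kappa\leq1$ and $\int k\,d\pi=\vartheta$. Then $\vartheta/\kappa$ is less than a right angle, and the bathtub principle gives
\begin{equation}\label{bath}
\int|\tau|\,k\,d\pi\geq\kappa\int_0^{\vartheta/\kappa}\tan t\,dt=\kappa\,\Phi(\vartheta/\kappa)\geq\Phi(\vartheta)/\kappa .
\end{equation}

\emph{The case $6\leq n\leq9$.} Here $\sqrt5<\gamma<3$. Put $x_0=x_-+2$, so that $l=x_0-\nu=3-\gamma$ lies in $(0,\frac67)$. Let $I=[x_0-1-s,x_0-1+s]$. By \eqref{rec},
\[
\log\phi(x_0+i\xi)-\log\phi(x_-+i\xi)=\int_I\frac{dx}{x+i\xi}.
\]
Consequently
\[
P=-\int_I\frac xR\,dx+2\int_\nu^{x_0}\frac{xb}R\,dx+\int_{x_0}^{x_+}\frac{xb}R\,dx,\qquad \vartheta=\int k\,d\pi,
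\]
where $k=\mathbf 1_I+m\mathbf 1_{[x_0,x_+]}$. By \eqref{b2} we have $k\leq1$. At $\xi=0$ the expression for $P$ vanishes. Subtracting $\omega$ times that identity and using \eqref{b1}, we get
\[
P\geq\int|\tau|\,k\,d\pi+2\int_\nu^{x_0}(b-\mathbf 1_I)\,\tau\,d\pi .
\]

The function $\tau\xi/R$ is a constant multiple of $\frac{x^2-\nu^2}{x^3}\cdot\frac{x^2}R$. It is non-negative and increasing on $[\nu,x_0]$, since $x_0<\sqrt3\,\nu$. The set $I\cap[\nu,x_0]$ is an initial segment of $[\nu,x_0]$, of relative length $\theta=(1-(1-s)/l)_+$. Hence $\int_\nu^{x_0}\mathbf 1_I\,\tau\,d\pi\leq\theta\int_\nu^{x_0}\tau\,d\pi$. On the other hand, \eqref{b1} gives
\[
b\geq s(1-\sigma^2/4)\geq1-\tfrac76(1-s)\qquad\text{for }x\geq\nu\geq2,
\]
so that $b\geq\theta$. Thus $P\geq\int|\tau|k\,d\pi$, and \eqref{bath} with $\kappa=1$ finishes this case.

\emph{The case $n\geq10$.} Now $\nu\geq4$ and $3<\gamma<\sqrt{2\nu+2}$. So $x_+\geq\nu+4$, $x_-\leq\nu-2$ and $x_-^2>(5-\sqrt{10})^2>\frac{10}3$. By \eqref{b2}, on $[x_-,x_+]$ we have $m\leq\kappa:=1-\frac{79}{80}(1-s)$. Put $M=\int_{x_-}^{x_+}|\tau|m\,d\pi$. Subtracting as before, and using \eqref{b1} to the right of $\nu$ and \eqref{b3} to the left, we find
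\[
P\geq M-s\sigma^2\frac{\xi^2}{\nu^2+\xi^2}\int_{x_-}^\nu\frac{3\nu^2+2x^2}{x^3R}\,dx .
\]
By \eqref{bath} it suffices to show that the last term is at most $(1-\kappa)M$. The lower bound in \eqref{b2} gives
\[
(1-\kappa)m\geq s(1-s)\Big(\frac{79}{80}-\frac{1-s^2}{x^2}\Big).
\]
Write $3\nu^2+2x^2=3(\nu^2-x^2)+5x^2$ and note that $(1+s)+(1-s^2)\leq\frac94$. It is then enough to check that
\begin{equation}\label{last}
\frac{10}3\int_{x_-}^\nu\frac{dx}{xR}\leq\int_{x_-}^\nu\Big(\frac{79}{80}-\frac9{4x^2}\Big)\frac{\nu^2-x^2}{xR}\,dx+\frac9{10}\int_\nu^{\nu+4}\frac{x^2-\nu^2}{xR}\,dx .
\end{equation}

The function $\frac9{4x^2}+\frac{10}{3(\nu^2-x^2)}$ is convex in $x^2$. It is less than $0.94$ at $x^2=\frac{10}3$ and less than $0.73$ at $x=\nu-1$. So on $[x_-,\nu-1]$ the integrand on the left of \eqref{last} is dominated by the first one on the right, and the latter stays non-negative on $[\nu-1,\nu]$.

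With $R_1=(\nu-1)^2+\xi^2$, the interval $[\nu-1,\nu]$ contributes at most $\frac{10}{9R_1}$ to the left-hand side. On $[\nu,\nu+4]$ we have $(x^2-\nu^2)/x\geq\frac32(x-\nu)$ and $R\leq\frac{64}9R_1$. The last term of \eqref{last} therefore exceeds $\frac3{2R_1}$. This proves \eqref{last}.
\end{proof}

\section{Optimal regularity of stable solutions}

Put
\[
\bar\delta=\delta_*(n,s)\ \text{ if }n\geq6,\qquad \bar\delta=s+\tfrac12\ \text{ if }n\leq5 .
\]
For $1<\delta<2$ we understand $C^\delta$ to mean $C^{1,\delta-1}$.

\begin{thm}\label{thm:main}
Let $n\geq1$, $s\in(0,1)$ and $\delta<\bar\delta$. Let $u$ be a stable solution in $B_1$, with $f$ non-negative and convex. Put $\cN=\|u\|_{L^1_s}$ if $\bar\delta>0$, and $\cN=\|u\|_{L^1_s}+\|u\|_{H^s(B_1)}$ otherwise. Then, for $x\in B_{1/2}$ and $0<\rho\leq\frac14$,
\begin{equation}\label{morrey}
\frac1{\rho^n}\int_{B_\rho(x)}f(u)\leq C\cN\rho^{\min(\delta,2s)-2s},
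\end{equation}
where $C$ depends only on $n,s,\delta$. Moreover,
\begin{align}
\|u\|_{C^\delta(B_{1/2})}&\leq C\cN&&\text{if }0<\delta<2s,\label{holder}\\
\frac1{\rho^n}\int_{B_\rho(x)}|u|&\leq C\cN\rho^\delta&&\text{if }\delta<0.\label{growth}
\end{align}
If $n\geq6$ and $\delta_*<2s$, each of these estimates fails for $\delta>\delta_*$ in its range.
\end{thm}

Since $s+\frac12\geq\min(1,2s)$, the theorem determines in every dimension which exponents $\delta<\min(1,2s)$ admit a universal H\"older estimate, apart from $\delta=\delta_*$. When $\bar\delta>2s$, it bounds $f(u)$ itself.

The statement on failure is proved in Example \ref{ex:sing}. We turn to the estimates. If $n\leq4$, regard $u$ as a function on $\R^5$ which does not depend on the new variables. This preserves the equation and the $L^1_s$ norm up to a constant. It also preserves stability, because $(|\xi|^2+|\xi'|^2)^s\geq|\xi|^{2s}$. So we assume $n\geq5$, and then $\bar\delta=\bar\gamma+s-\nu$.

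The argument is driven by the difference
\[
\cB(g)=\tE(g)-\cE(g).
\]
By Lemma \ref{lem:markov}(i) there are symmetric positive measures $p_t$ such that $\langle e^{-t\tH}g,h\rangle=\iint g(x)h(y)\,p_t(dx,dy)$. Put $\Pi=\frac s{\Gamma(1-s)}\int_0^\infty t^{-1-s}p_t\,dt$. Subordination gives
\[
\tE(g,h)=\frac s{\Gamma(1-s)}\int_0^\infty t^{-1-s}\langle g-e^{-t\tH}g,h\rangle\,dt .
\]
In particular $\tE(g,h)\leq0$ if $g,h\geq0$ and $gh=0$. Also, for bounded Lipschitz $\zeta$ and $0\leq w\in H^1$,
\begin{equation}\label{G}
\cG_w(\zeta):=\tE(\zeta w)-\tE(w,\zeta^2w)=\frac12\iint(\zeta(x)-\zeta(y))^2w(x)w(y)\,\Pi(dx,dy).
\end{equation}

\begin{lemma}\label{lem:B}
{\rm(i)} The form $\cB$ is non-negative on $H^1$, and for $g,\Psi\in H^1$,
\[
\Big|\int\frac{\Psi g}r\Big|+\Big|\int\frac{\Psi\,Jg}r\Big|\leq C\,\|(-\Delta)^{(1-s)/2}\Psi\|_2\,\cB(g)^{1/2}.
\]

{\rm(ii)} If $\zeta$ is radial, bounded and Lipschitz, and $v\in H^1$, then
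\[
\tE(\zeta v_+)\leq\tE(v,\zeta^2v_+)+s\|\zeta'\|_\infty^2\,\|\tH^{(s-1)/2}v\|_2^2 .
\]

{\rm(iii)} Let $0<\gamma<\bar\gamma$, $\varepsilon>0$ and $\eta=\max(r,\varepsilon)^{-\gamma}$. If $0\leq w\in H^1$ has compact support, then
\[
\cG_w(\eta)\leq(\gamma/\bar\gamma)^2\,\cB(\eta w).
\]
\end{lemma}

\begin{proof}
(i) By \eqref{b1} and Stirling's formula, uniformly in $\mu\geq\frac32$,
\[
\Theta_{\mu+1}(i\xi)-\Theta_\mu(i\xi)\geq2\Theta_\mu(i\xi)\int_\mu^{\mu+1}\frac{xb}R\,dx\geq c(\mu^2+\xi^2)^{s-1}.
\]
By Stirling's formula again, the symbol in \eqref{mellin} for the order $s-1$ is at most $C(\mu^2+\xi^2)^{s-1}$, both at $\mu$ and at $\mu+1$. Hence $(-\Delta)^{(s-1)/2}(g/r)$ and $(-\Delta)^{(s-1)/2}(Jg/r)$ have $L^2$ norm at most $C\cB(g)^{1/2}$. The claim follows by duality.

(ii) For $\lambda>0$ let $\tE_\lambda$ be the form of $\lambda\tH(\lambda+\tH)^{-1}$. Then
\[
\tE=\frac{\sin\pi s}\pi\int_0^\infty\tE_\lambda\,\lambda^{s-2}d\lambda,\qquad \tE_\lambda(g)=\min_{G\in H^1}\big\{\lambda\|g-G\|_2^2+q(G)\big\}.
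\]
With $W=\lambda(\lambda+\tH)^{-1}v$ we have $\tE_\lambda(v,g)=\lambda\langle v-W,g-G\rangle+q(W,G)$ for every $G\in H^1$. Take $g=\zeta^2v_+$ and $G=\zeta^2W_+$. Since $\zeta$ is radial and $e^{-t\Lambda}$ is Markov, \eqref{q} gives $q(W,\zeta^2W_+)\geq q(\zeta W_+)-\|\zeta'W_+\|_2^2$. Also $(v-W)(v_+-W_+)\geq(v_+-W_+)^2$. Therefore
\[
\tE_\lambda(v,\zeta^2v_+)\geq\tE_\lambda(\zeta v_+)-\|\zeta'\|_\infty^2\|W\|_2^2 .
\]
Integrate in $\lambda$, using $\frac{\sin\pi s}\pi\int_0^\infty\lambda^s(\lambda+t)^{-2}d\lambda=st^{s-1}$.

(iii) For $h\geq0$ put
\[
\mathcal K(h)=\iint h(x)h(y)\Big[\cosh\Big(\bar\gamma\log\frac{|x|}{|y|}\Big)-1\Big]\Pi(dx,dy).
\]
We have $|\log(\eta(x)/\eta(y))|\leq\gamma\,|\log(|x|/|y|)|$, and $(\cosh t-1)/t^2$ increases on $(0,\infty)$. So \eqref{G} gives $\cG_w(\eta)\leq(\gamma/\bar\gamma)^2\mathcal K(\eta w)$.

If $h\in H^1$ is supported in an annulus, subordination gives $\mathcal K(h)=\tE(h)-\tE(r^{\bar\gamma}h,r^{-\bar\gamma}h)$. The function $\Theta_{\mu+1}$ is holomorphic, with polynomial growth, on $|\Re z|\leq\bar\gamma$. Shifting the line of integration in \eqref{mellin}, first for smooth $h$ and then by density, we obtain
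\[
\tE(r^{\bar\gamma}h,r^{-\bar\gamma}h)=\sum_j\int\Re\Theta_{\nu+\ell_j+1}(\bar\gamma+i\xi)\,|\widehat h_j(\xi)|^2d\xi\geq\cE(h),
\]
by Lemma \ref{lem:symbol}. Thus $\mathcal K(h)\leq\cB(h)$. Cutting off near the origin and using monotone convergence, we extend this to $h=\eta w$.
\end{proof}

The next lemma uses the convexity of $f$ but not its sign.

\begin{lemma}\label{lem:onesided}
Let $u$ be a stable solution in $B_6$, and put $\cN_1=\|u\|_{L^1_s}+\|u\|_{H^s(B_6)}$. For $s-\nu<\delta<\bar\delta$ and $\rho\leq2$,
\[
\int_{B_\rho}(Du)_+\leq C\cN_1\,\rho^{n-1+\delta}.
\]
\end{lemma}

\begin{proof}
Take smooth radial cut-offs $0\leq\chi_0,\chi_1\leq1$, such that $\chi_0=1$ on $B_4$ with support in $B_5$, and $\chi_1=1$ on $B_2$ with support in $B_3$. Put $u_0=\chi_0u$ and $v=Du_0\in H^1$. Then $\|u_0\|_{H^s}\leq C\cN_1$, and $v=Du$ in $B_4$.

In $B_3$ we have $Lu_0=f(u)+k$ with $\|k\|_{C^2(B_3)}\leq C\cN_1$, so that $|Dk|\leq C\cN_1$. Let $\zeta$ be radial and Lipschitz, with support in $\overline B_3$. Lemma \ref{lem:markov}(ii) and (iii) give
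\[
\tE(v,\zeta^2v_+)\leq\int f'(u)(\zeta v_+)^2+C\cN_1\int\zeta^2v_+ .
\]
Apply stability to the first term, and Lemma \ref{lem:B}(i) with $\Psi=r\zeta$ to the second. We obtain
\begin{equation}\label{star}
\tE(v,\zeta^2v_+)-\cE(\zeta v_+)\leq C\cN_1\|r\zeta\|_{H^1}\,\cB(\zeta v_+)^{1/2}.
\end{equation}
Combined with Lemma \ref{lem:B}(ii) and Lemma \ref{lem:markov}(ii), this yields
\begin{equation}\label{first}
\cB(\zeta v_+)\leq C_\zeta\,\cN_1^2,
\end{equation}
where $C_\zeta$ depends on the Lipschitz norm of $\zeta$.

Now let $\gamma=\delta-s+\nu\in(0,\bar\gamma)$ and $\varepsilon\in(0,1)$. Put
\[
\eta=\max(r,\varepsilon)^{-\gamma},\qquad\zeta=(\eta-1)_+,\qquad w=\chi_1v_+,\qquad X=\cB(\zeta w)^{1/2}.
\]
Then $\zeta w=\zeta v_+$. As $\gamma<\frac n2$, the norm $\|r\zeta\|_{H^1}$ is bounded uniformly in $\varepsilon$. We split $v=w-\chi_1v_-+(1-\chi_1)v$ in \eqref{star}.

The middle term contributes $-\tE(\chi_1v_-,\zeta^2w)\geq0$. For the last term,
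\[
\tE((1-\chi_1)v,\zeta^2w)=\int k_1\,\zeta\,J(\zeta w),\qquad k_1(x)=-c_{n,s}\int\frac{(1-\chi_1(y))\,Jv(y)}{|x-y|^{n+2s}}\,dy,
\]
where $c_{n,s}$ is the constant in the kernel of $L$. Since $\|Jv\|_{H^{-1}}\leq C\cN_1$, we have $\|k_1\|_{C^1(B_1)}\leq C\cN_1$. By Lemma \ref{lem:B}(i) with $\Psi=r\zeta k_1$, this term is at most $C\cN_1X$ in absolute value. So \eqref{star} becomes
\[
X^2-\cG_w(\zeta)=\tE(w,\zeta^2w)-\cE(\zeta w)\leq C\cN_1X .
\]

By \eqref{G} we have $\cG_w(\zeta)\leq\cG_w(\eta)$. The function $\eta-\zeta=\min(1,r^{-\gamma})$ does not depend on $\varepsilon$, so \eqref{first} gives $\cB(\eta w)^{1/2}\leq X+C\cN_1$. By Lemma \ref{lem:B}(iii),
\[
X^2\leq(\gamma/\bar\gamma)^2(X+C\cN_1)^2+C\cN_1X .
\]
Since $\gamma<\bar\gamma$, it follows that $\cB(\eta w)\leq C\cN_1^2$, uniformly in $\varepsilon$.

Finally, take $\varepsilon<\rho$ and apply Lemma \ref{lem:B}(i) with $\Psi=r\chi_1(x/\rho)$. This gives $\int_{B_\rho}\eta w\leq C\cN_1\rho^{n/2+s}$. As $\eta\geq\rho^{-\gamma}$ on $B_\rho$ and $\gamma+\frac n2+s=n-1+\delta$, the lemma follows.
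\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\delta>s-\nu$ and $\delta\neq2s$. We first prove the estimates with the $H^s$ norm included in $\cN$. By translation, scaling and covering, for \eqref{morrey} it suffices to treat $x=0$ in the setting of Lemma \ref{lem:onesided}.

Let $\varphi$ be a smooth radially non-increasing function, equal to $1$ on $B_1$ and supported in $B_2$. Put $\varphi_\rho=\varphi(\cdot/\rho)$ and $M(t)=\int_{B_t}L\varphi_\rho$. Then
\[
M(t)=c_{n,s}\int_{B_t}\int_{B_t^c}\frac{\varphi_\rho(x)-\varphi_\rho(y)}{|x-y|^{n+2s}}\,dy\,dx\geq0 .
\]
Since $\int L\varphi=0$ and $|L\varphi|\leq C(1+r)^{-n-2s}$, we also have
\[
M(t)\leq C\rho^{n-2s}\min\big((t/\rho)^n,(\rho/t)^{2s}\big).
\]
Let a bar denote the mean over spheres. Then $-\bar u'=\overline{Du}\leq\overline{(Du)_+}$. Splitting $u=\varphi u+(1-\varphi)u$ and integrating by parts in the radius, we get
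\[
\int f(u)\varphi_\rho=\int u\,L\varphi_\rho\leq C\rho^n\|u\|_{L^1_s}+\int_0^2\overline{(Du)_+}(t)\,M(t)\,dt .
\]
By Lemma \ref{lem:onesided}, the integral of $\overline{(Du)_+}$ over $[t/2,t]$ is at most $C\cN_1t^\delta$. Summing over dyadic $t$ and using $f\geq0$ gives \eqref{morrey}. In the original scale, the same argument allows any $x\in B_{3/4}$ and $\rho\leq\frac18$.

Next let $\delta<2s$ and $g=f(u)\mathbf 1_{B_{5/8}}$. The difference between $u$ and the Riesz potential $L^{-1}g$ is $s$-harmonic in $B_{5/8}$, so its $C^2(B_{9/16})$ norm is at most $C\cN$. Cut the Riesz kernel smoothly into a part supported away from the origin and pieces $K_j$, $j\geq0$, supported where $r\asymp2^{-j}$. By \eqref{morrey},
\[
\|\nabla^i(K_j*g)\|_\infty\leq C\cN\,2^{j(i-\delta)},\qquad i=0,1,2 .
\]
For non-integer $\delta>0$ this gives \eqref{holder}, and $\delta=1$ follows from a slightly larger exponent. For $\delta<0$, the pieces with $2^{-j}\geq\rho$ sum to at most $C\cN\rho^\delta$. The mean of the remaining pieces over $B_\rho(x)$ is at most $C\rho^{2s-n}\int_{B_{C\rho}(x)}g\leq C\cN\rho^\delta$. With a covering argument this gives \eqref{growth}.

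It remains to remove the $H^s$ norm when $\bar\delta>0$. Suppose that $u$ is a stable solution in a neighbourhood of $\overline B_2$, and put $S=\sup_{B_2}|u|$ and $E=\|u\|_{L^1_s}$. We have
\[
\cE(\varphi u)=\int\varphi^2uf(u)+\frac{c_{n,s}}2\iint u(x)u(y)\frac{(\varphi(x)-\varphi(y))^2}{|x-y|^{n+2s}}\,dx\,dy .
\]
As $f\geq0$ and $\int\varphi^2f(u)=\int u\,L\varphi^2\leq CE$, it follows that $\|u\|_{H^s(B_1)}^2\leq CSE$. So \eqref{holder} gives $|u(0)|\leq\varepsilon S+C_\varepsilon E$ for every $\varepsilon>0$.

Return to a solution in $B_1$. Put $d(x)=\frac{15}{16}-|x|$ and apply this inequality after rescaling $B_{d(x)/2}(x)$ to $B_2$. We obtain
\[
\sup d^n|u|\leq2^n\varepsilon\sup d^n|u|+C_\varepsilon\|u\|_{L^1_s},
\]
with suprema over $B_{15/16}$. Thus $u$ is bounded in $B_{7/8}$ by $C\|u\|_{L^1_s}$, and so are its local $H^s$ norms there. A covering argument completes the proof.
\end{proof}

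\section{The touchdown problem}

Let $\Omega$ be a bounded Lipschitz domain. Let $g\leq0$ be continuous on $\R^n$, with $\|g\|_{L^1_s}<\infty$. Let $f$ be smooth, non-negative, non-decreasing and convex on an interval contained in $(-\infty,1)$ whose upper end is $1$. We consider
\begin{equation}\label{mems}
Lu=\lambda f(u)\ \text{ in }\Omega,\qquad u=g\ \text{ outside }\Omega .
\end{equation}

\begin{thm}\label{thm:mems}
Assume one of the following conditions.
\begin{enumerate}
\item[(a)] $\bar\delta>2s$ and $f(1-)=\infty$.
\item[(b)] $\bar\delta>s$ and $\int^1f=\infty$.
\item[(c)] For some $p>0$, $\bar\delta>2s/(p+1)$ and $\limsup_{t\uparrow1}(1-t)^pf(t)>0$.
\end{enumerate}
Then there is $\varepsilon>0$ such that, for all $\lambda>0$, every stable solution $u\in C(\R^n)$ of \eqref{mems} satisfies $u\leq1-\varepsilon$. For $n\geq6$, the conditions on $\bar\delta$ in {\rm(b)} and {\rm(c)} cannot be relaxed.
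\end{thm}

In particular the extremal solution, which is the increasing limit of the minimal stable solutions, stays away from $1$ and is classical. Sharpness is shown in Example \ref{ex:sing}. That example has $g\neq0$, and we do not claim to construct touchdown with $g=0$.

\begin{proof}
Suppose that $u_k(x_k)\to1$ for solutions $u_k$ with parameters $\lambda_k$. Put
\[
d_k=\operatorname{dist}(x_k,\partial\Omega),\qquad\kappa_k=\lambda_kd_k^{2s},\qquad w_k=u_k(x_k+d_k\,\cdot).
\]
Then $w_k\leq1$ is a stable solution of $Lw_k=\kappa_kf(w_k)$ in $B_1$. By the maximum principle, $u_k$ lies above the $s$-harmonic extension of $g$, which is bounded in $\Omega$. Hence $\|w_k\|_{L^1_s}\leq C$. Since $\Omega$ is Lipschitz, $w_k\leq0$ on a subset of $B_2\setminus B_1$ whose measure is bounded below. Adding variables if necessary, we assume $n\geq5$. Fix any $0<\delta<\min(\bar\delta,2s)$.

We claim that $\liminf\kappa_k>0$. The Poisson kernel and the Green function of $B_{1/2}$ give, for some $c_0>0$,
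\begin{equation}\label{green}
w_k(0)\leq1-c_0+C\int_{B_{1/2}}|y|^{2s-n}\kappa_kf(w_k)\,dy .
\end{equation}
For $t<1$, convexity and monotonicity give $f(w_k)\leq f(t)+(1-t)f'(w_k)$. Stability gives $\int_{B_{1/2}}\kappa_kf'(w_k)\leq C$. Use these facts outside $B_\rho$, and \eqref{morrey} inside it. The integral in \eqref{green} is then at most
\[
C\rho^\delta+C\rho^{2s-n}\big(\kappa_kf(t)+1-t\big).
\]
If $\kappa_k\to0$ along a subsequence, let $k\to\infty$, then $t\uparrow1$, then $\rho\downarrow0$. This gives $1\leq1-c_0$, and the claim is proved.

In case (a), \eqref{morrey} with an exponent in $(2s,\bar\delta)$ gives $\kappa_kf(w_k(0))\leq C$. This is a contradiction.

In the other cases, \eqref{holder} shows that the mean of $w_k$ over $B_\rho$ is at least $w_k(0)-C\rho^\delta$. By Jensen's inequality and \eqref{morrey}, for small $\rho$ and large $k$,
\[
\kappa_kf\big(w_k(0)-C\rho^\delta\big)\leq C\rho^{\delta-2s}.
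\]
Letting $k\to\infty$ we obtain $f(t)\leq C(1-t)^{1-2s/\delta}$ near $t=1$. This contradicts (b) if we choose $\delta>s$, and (c) if we choose $\delta>2s/(p+1)$.
\end{proof}

\section{Examples}

\begin{exa}[Homogeneous solutions and sharpness]\label{ex:sing}
Let $n\geq6$ and $\delta_*\leq\delta<2s$. Put $U=(1-r^\delta)/\delta$ and $h=\Theta_{\nu+1}(\delta-s+\nu)$, so that $0<h\leq\Theta_\nu(0)$. By \eqref{T},
\[
LU=f(U),\qquad f(t)=\frac h{2s-\delta}(1-\delta t)^{1-2s/\delta},\qquad f'(U)=h\,r^{-2s}.
\]
For $\delta=0$ these formulae are understood as limits. The function $f$ is positive, increasing and convex on $\{\delta t<1\}$, and $U$ satisfies the stability inequality by Hardy's inequality. As $\delta>s-\frac n2$, we have $U\in H^s_{\rm loc}$ and $f(U)\in L^{2n/(n+2s)}(B_1)$.

We approximate $U$ by smooth stable solutions. Let $\mathsf G$ be the Green operator of $B_1$, and write $U=U_0+\mathsf Gf(U)$. Here $U_0\leq0$ is the $s$-harmonic extension of the exterior values of $U$. If $\delta>0$, put $f_k=(1-\frac1k)f$. If $\delta\leq0$, define $f_k$ on $[t_0,\infty)$, where $t_0=\inf_{B_1}U_0$, by $f_k(t_0)=f(t_0)$ and $f_k'=kf'/(k+f')$. In both cases $f_k$ is convex and increasing, $f_k\uparrow f$ and $f_k'\leq f'$.

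Monotone iteration from $U_0$ gives the minimal solution $w_k\leq U$ of $w_k=U_0+\mathsf Gf_k(w_k)$. If $\delta>0$, it lies below the supersolution $U_0+(1-\frac1k)(U-U_0)\leq(1-\frac1k)/\delta$. If $\delta\leq0$, it is bounded by a bootstrap, since $f_k$ is Lipschitz. So $w_k$ is continuous, and smooth in $B_1$. It is stable, because $f_k'(w_k)\leq f'(U)$. Its norms in $L^1_s$ and $H^s(B_1)$ are bounded, because $0\leq f_k(w_k)\leq f(U)$.

The sequence $w_k$ increases to a solution $w$ of $w=U_0+\mathsf Gf(w)$. By convexity, $z=U-w\geq0$ satisfies
\[
\cE(z)=\int(f(U)-f(w))z\leq\Theta_\nu(0)\int z^2r^{-2s}.
\]
Hardy's inequality is strict unless $z=0$, so $w_k\uparrow U$.

Any estimate of Theorem \ref{thm:main} therefore passes to $U$. Taking $\delta=\delta_*$ shows that no larger exponent is possible there. Taking $\delta=2s/(p+1)\geq\delta_*$, the functions $\delta w_k$ are stable solutions of \eqref{mems} in $B_1$, with nonlinearity $(1-t)^{-p}$ and $g=\min(0,1-r^\delta)$. Their maxima tend to $1$. So (c) is sharp, and the case $p=1$ shows that (b) is sharp.
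\end{exa}

\begin{exa}[The inverse square law]
For $f(t)=(1-t)^{-2}$, condition (c) reads $\bar\delta>2s/3$. We show that, for every $s\in(0,1)$, it holds if and only if $n\leq7$.

For $n\leq6$ we have $\bar\delta>s$, by Lemma \ref{lem:loc}. For $n\geq7$ the condition is $\gamma_*>\nu-s/3$.

Let $n=7$. If $s\geq\frac16$, then $\gamma_*>\sqrt6>\frac52-\frac s3$. If $s\leq\frac16$, then \eqref{rec} and the bound $F(x)\geq sx/(x^2+\frac13)$ give
\[
\log\frac{\phi(1)\phi(6)}{\phi(\frac52)^2}\geq\frac s2\log\frac{(9+\frac13)(36+\frac13)}{(\frac{25}4+\frac13)^2}-\log\frac{2+s}{2-s}\geq1.02\,s-1.01\,s>0 .
\]
Hence $\gamma_*>\frac52$.

Let $n=8$ and $\gamma=3-\frac s3$. Then
\[
x_+^2(x_-^2+\sigma^2)=\Big(7-\frac s3\Big)^2\Big(\frac43+\frac{2s}3-\frac{2s^2}9\Big).
\]
This increases on $[0,1]$ up to $(80/9)^2<81$, so $\gamma_*<\gamma$ by Lemma \ref{lem:loc}. For $n\geq9$, the same lemma gives $\gamma_*<\sqrt{2\nu+2}<\nu-\frac13$.
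\end{exa}

\begin{exa}[General non-integrable nonlinearities]
Condition (b) holds for all $s$ when $n\leq6$. By the previous example it never holds when $n\geq8$. In dimension $7$ it is equivalent to $\phi(1)\phi(6)>\phi(\frac52)^2$. For $s=\frac12$ this inequality reads
\[
\frac{77}{60}>\frac4\pi,
\]
which is true. So for the half-Laplacian, no convex non-integrable nonlinearity produces touchdown up to dimension $7$. This is one dimension more than for the Laplacian. By (a), if $n\leq5$ and $s<\frac12$, touchdown is excluded however slowly $f$ blows up.
\end{exa}

\begin{exa}[Unbounded extremal solutions]
Suppose that $n\geq6$ and \eqref{threshold} fails, so that $\delta_*\leq0$. Let $\Omega$ be smooth, bounded and convex. Let $f$ be smooth, convex, non-decreasing and superlinear on $[0,\infty)$, with $f(0)>0$. By \cite{RS}, the minimal solutions $u_\lambda$ of $Lu=\lambda f(u)$ with zero exterior data are stable, and they increase to an extremal solution $u^*\in H^s(\R^n)$. Since
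\[
\cE(u_\lambda)=\lambda\int f(u_\lambda)u_\lambda\leq\lambda\int f(u_\lambda)u^*=\cE(u_\lambda,u^*),
\]
we have $\cE(u_\lambda)\leq\cE(u^*)$. So \eqref{growth} holds for $u^*$, locally uniformly in $\Omega$, for every $\delta<\delta_*$. In the unit ball $u^*$ is radially decreasing, and we obtain
\[
u^*(x)\leq C|x|^\delta\qquad\text{for every }\delta<\delta_* .
\]
By Lemma \ref{lem:loc}, $\delta_*>s+1-\frac n2+\sqrt{n-1}$. For convex $f$, this strictly improves the exponent of \cite{SP}.
\end{exa}

\end{document}
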